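# Associated cycles, wave front cycles, and the asymptotics of $K$-types

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An irreducible representation of a real reductive group has two nilpotent cycles attached to it. One is read off from the Harish-Chandra module [V1], [V2], the other from the singularity of the character at the identity [BV]. Schmid and Vilonen [SV1] proved the conjecture of Barbasch and Vogan that the two agree. We give a short proof of their theorem, by showing that both cycles can be recovered, in the same way, from the asymptotic distribution of $K$-types.

Let $G_{\mathbb R}$ be a reductive Lie group in Harish-Chandra's class, $K_{\mathbb R}$ a maximal compact subgroup, and $K$ the complexification of $K_{\mathbb R}$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the complexified Cartan decomposition, $\theta$ for the Cartan involution, and a bar for conjugation with respect to $\mathfrak g_{\mathbb R}$. We identify $\mathfrak g$ with $\mathfrak g^*$ by an invariant form $B$ which is positive on $\mathfrak p_{\mathbb R}$ and negative on $\mathfrak k_{\mathbb R}$. Let $\mathcal N$ be the nilpotent cone. There are finitely many $K$-orbits $Y_j$ in $\mathcal N\cap\mathfrak p$, and finitely many $G_{\mathbb R}$-orbits $\mathcal O_j$ in $\mathcal N\cap i\mathfrak g_{\mathbb R}$.

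Consider an irreducible admissible representation $\pi$. A $K$-invariant good filtration of its Harish-Chandra module yields a finitely generated, graded, $K$-equivariant module $E$ over $S(\mathfrak p)\cong\mathbb C[\mathfrak p]$, supported in $\mathcal N\cap\mathfrak p$. If $k$ is the dimension of the support, the associated cycle is

$$\operatorname{Ass}(\pi)=\sum_{\dim_{\mathbb C}Y_j=k}a_j\,[Y_j]\ \neq\ 0,\tag{1.1}$$

where $a_j$ is the multiplicity of $E$ along $Y_j$.

An orbit $\mathcal O_j$ of dimension $2d$ carries the symplectic form $\sigma/i$, with $\sigma_\xi([x,\xi],[y,\xi])=B(\xi,[x,y])$, and the Liouville measure $\beta_j=|(\sigma/2\pi i)^d/d!|$. We take Fourier transforms in the form $\hat m(x)=\int e^{B(\xi,x)}dm(\xi)$. Let $\Theta_\pi$ be the character and $\theta_\pi=J^{1/2}\exp^*\Theta_\pi$, where $J$ is the Jacobian of $\exp$. By [BV] there is an integer $d$ such that, in the sense of distributions,

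$$\lim_{t\to0^+}t^d\,\theta_\pi(tx)=\sum_{\dim_{\mathbb R}\mathcal O_j=2d}b_j\,\hat\beta_j(x)\ \ne\ 0 .\tag{1.2}$$

The wave front cycle is $\operatorname{WF}(\pi)=\sum b_j[\mathcal O_j]$.

Every nonzero $Y_j$ contains an element $e$ such that $e$, $f=\bar e$ and $h=[e,f]\in i\mathfrak k_{\mathbb R}$ satisfy $[h,e]=2e$. The Kostant-Sekiguchi correspondence [Se], with the sign convention of [SV1, (6.7)], is the bijection

$$K\cdot e\ \longleftrightarrow\ G_{\mathbb R}\cdot\tfrac12(e-f-h),\qquad\{0\}\longleftrightarrow\{0\}.\tag{1.3}$$

We number the orbits so that $Y_j$ corresponds to $\mathcal O_j$.

**1.4 Theorem.** *One has $d=k$, and $a_j=b_j$ for all $j$. Thus (1.3) carries $\operatorname{Ass}(\pi)$ to $\operatorname{WF}(\pi)$.*

In [SV1] the group is assumed to be linear. That hypothesis plays no role here.

The theorem reduces at once to connected semisimple groups, and for these it rests on two statements about orbits. Let $\operatorname{pr}:i\mathfrak g_{\mathbb R}\to i\mathfrak k_{\mathbb R}$ be the projection. Let $\nu(Y_j)$ be the Duistermaat-Heckman measure of $Y_j$, that is, the image in $i\mathfrak k_{\mathbb R}$ of its suitably normalized Euclidean volume under the moment map $v\mapsto[\bar v,v]$.

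**1.5 Theorem.** *For every $j$, $\operatorname{pr}_*\beta_j=\nu(Y_j)$.*

**1.6 Theorem.** *The measures $\nu(Y_j)$ are linearly independent.*

The argument can be summarized by the square

$$\begin{array}{ccc}
\{\text{irreducible representations}\}&\xrightarrow{\ \operatorname{Ass}\ }&\{\text{cycles in }\mathcal N\cap\mathfrak p\}\\
{\scriptstyle\operatorname{WF}}\big\downarrow&&\big\downarrow{\scriptstyle\nu}\\
\{\text{cycles in }\mathcal N\cap i\mathfrak g_{\mathbb R}\}&\xrightarrow{\ \operatorname{pr}_*\beta\ }&\{\text{measures on }i\mathfrak k_{\mathbb R}\}.
\end{array}\tag{1.7}$$

Both paths compute the leading term of the $K$-character, as we check in Section 3. Theorem 1.5, proved in Section 4, says that (1.3) matches the two arrows into the lower right corner. Theorem 1.6, proved in Section 5, says that these arrows lose nothing. Section 6 draws the conclusion.

The proof in [SV1] passes through localization on both sides, the Matsuki correspondence for sheaves, characteristic cycles in an o-minimal category, an integral formula for characters, and the estimates of [SV2]. It also gives finer information on characteristic cycles, which we do not recover. We use none of these tools. Apart from the definitions above and standard facts, our one input is the Kronheimer-Vergne diffeomorphism $Y_j\cong\mathcal O_j$ [Kr], [Ve1], [Br]. This is an older result on the geometry of a single orbit, and it is stated in (4.2).

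The link between the character and the asymptotics of $K$-types goes back to [BV] and [KV]. Theorem 1.5 is a form of a conjecture of Vogan. King [Ki] verified that conjecture in a number of cases. Vergne [Ve2], whose work is the closest to ours, proved it for complex groups, and also related the multiplicities in the coordinate ring of a cone to its Duistermaat-Heckman measure. Section 3 is largely an adaptation of this earlier work and of [Ro]. The main new point is Theorem 1.6. It has a counterpart in equivariant K-theory, where a class on $\mathcal N\cap\mathfrak p$ is determined by all of its $K$-multiplicities [AV]. We need a statement about leading terms, and we prove it directly.

## 2. Duistermaat-Heckman measures

Until Section 6, $G_{\mathbb R}$ is connected and semisimple with finite center, and $B$ is the Killing form. In particular $K$ is connected. We use the norm $|\zeta|^2=-B(\zeta,\theta\bar\zeta)$ on $\mathfrak g$, and we put $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$.

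Let $Y\subset\mathfrak p$ be an irreducible, locally closed, $K$-stable subvariety of dimension $k$. Let $\rho$ be a smooth, $K_{\mathbb R}$-invariant, plurisubharmonic function on its regular part. Set $\omega_\rho=dd^c\rho$, and define $\mu_\rho$, with values in $i\mathfrak k_{\mathbb R}$, by

$$B(\mu_\rho(v),\zeta)=-\tfrac12\,\tfrac d{dt}\rho(\exp(t\zeta)v)\big|_{t=0}=-(d^c\rho)(i\zeta\cdot v)\qquad(\zeta\in i\mathfrak k_{\mathbb R}).\tag{2.1}$$

Cartan's formula gives

$$\iota_{i\zeta}\,\omega_\rho=d\,B(\mu_\rho,\zeta).\tag{2.2}$$

The same equation holds on $\mathcal O_j$, with $\sigma/i$ and $\operatorname{pr}$ in place of $\omega_\rho$ and $\mu_\rho$. We define

$$\nu(Y,\rho)=(\mu_\rho)_*\big((\omega_\rho/2\pi)^k/k!\big).\tag{2.3}$$

When $\rho=|v|^2$ we omit it from the notation. In that case $\mu(v)=[\bar v,v]$.

Let $Z_r$ be the set of $v\in\mathfrak p$ for which the eigenvalues $\lambda_i$ of $\operatorname{ad}v$ satisfy $\sum|\lambda_i|^2\le r^2$. It is closed and $K$-stable, and $Z_0=\mathcal N\cap\mathfrak p$. We claim that

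$$\mu\ \text{ is proper on each }Z_r.\tag{2.4}$$

Otherwise there are $v_n\in Z_r$ with $|v_n|\to\infty$ and $\mu(v_n)$ bounded. A limit point $v$ of $v_n/|v_n|$ is then nilpotent and commutes with $\bar v$. Since $\operatorname{ad}\bar v$ is the adjoint of $\operatorname{ad}v$, this forces $v=0$, a contradiction.

Hence $\nu(Y_j)$ is locally finite. It is homogeneous, and therefore tempered. The same is true of $\operatorname{pr}_*\beta_j$. Indeed, $\beta_j$ is locally finite on $i\mathfrak g_{\mathbb R}$ [Ra], and $|\xi|^2=2|\operatorname{pr}\xi|^2$ on $\mathcal O_j$ because $B(\xi,\xi)=0$ there.

## 3. Restriction to the maximal compact subgroup

Let $m(\tau)$ be the multiplicity in $\pi$ of the $K$-type $\tau$, and $\chi_\tau$ the character of $\tau$. Since $m(\tau)=O(\dim\tau)$, the sum $\Theta_K=\sum m(\tau)\chi_\tau$ is a distribution on $K_{\mathbb R}$. Put $\theta_K=J_K^{1/2}\exp^*\Theta_K$, with $J_K$ the Jacobian for $K_{\mathbb R}$. We compute the leading term of $\theta_K$ twice. Both limits are limits of distributions on $\mathfrak k_{\mathbb R}$.

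**3.1 Proposition.** $\displaystyle\lim_{t\to0^+}t^d\theta_K(tx)=\sum b_j\,\widehat{\operatorname{pr}_*\beta_j}(x)$.

*Proof.* The Casimir operator acts on $\Theta_\pi$ by a scalar, and the conormal directions of the cosets $gK_{\mathbb R}$ are noncharacteristic for it. So $\Theta_\pi$ has a restriction to $K_{\mathbb R}$, which can be computed in any coordinates [Ho, 8.2.4, 8.3.1]. For $\varphi\in C^\infty(K_{\mathbb R})$ the operator $\pi(\varphi)$ is of trace class. Integrating $\Theta_\pi$ against $\varphi$ along $\exp(y)K_{\mathbb R}$, $y\in\mathfrak p_{\mathbb R}$, gives the continuous function $\operatorname{tr}(\pi(\exp y)\pi(\varphi))$. Its value at $y=0$ shows that the restriction is $\Theta_K$. Thus $\theta_\pi|_{\mathfrak k_{\mathbb R}}$ differs from $\theta_K$ by a smooth factor equal to $1$ at the origin. It remains to see that restriction commutes with the limit (1.2).

Let $u_t(x)=t^d\theta_\pi(tx)$, and let $u_0$ be the limit. Harish-Chandra's differential equation for $\theta_\pi$ gives $(\Delta_{\mathfrak p}-\Delta_{\mathfrak k})u_t=ct^2u_t$, where $c$ is a constant and $\Delta_{\mathfrak p}$, $\Delta_{\mathfrak k}$ are the Euclidean Laplacians. For $\varphi\in C_c^\infty(\mathfrak k_{\mathbb R})$ and small $t\geq 0$, consider the distribution

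$$U_t^\varphi(y)=\int_{\mathfrak k_{\mathbb R}}u_t(x+y)\varphi(x)\,dx$$

on the unit ball of $\mathfrak p_{\mathbb R}$. It satisfies

$$\Delta_{\mathfrak p}^N\,U_t^\varphi=U_t^{(\Delta_{\mathfrak k}+ct^2)^N\varphi}\qquad(N\ge0).$$

By Banach-Steinhaus, on any bounded set $u_t\to u_0$ in some Sobolev space $H^{-m}$. Hence $\Delta_{\mathfrak p}^NU_t^\varphi\to\Delta_{\mathfrak p}^NU_0^\varphi$ in $H^{-m}$, with $m$ independent of $N$. By elliptic regularity, $U^\varphi_t\to U^\varphi_0$ in $C^\infty$. Now evaluate at $y=0$. The left side is the restriction of $u_t$ applied to $\varphi$, and $U_0^\varphi(0)=\sum b_j\int\hat\varphi(\operatorname{pr}\xi)\,d\beta_j(\xi)$. $\square$

**3.2 Proposition.** $\displaystyle\lim_{t\to0^+}t^k\theta_K(tx)=\sum a_j\,\widehat{\nu(Y_j)}(x)$.

The $K$-types of $\pi$ are those of $E=\bigoplus E_n$. We first use the grading to make the character converge. For a $k$-dimensional cone $Y\subset\mathfrak p$, $x\in\mathfrak k_{\mathbb R}$, and $\operatorname{Re}\varepsilon>0$, put

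$$I(Y)=\int_Ye^{\Phi}\,(\omega/2\pi)^k/k!\,,\qquad\Phi=B(\mu(v),x)-\varepsilon|v|^2,$$

and extend $I$ linearly to cycles. The following is a version of Rossmann's formula for equivariant multiplicities [Ro].

**3.3 Lemma.** $\displaystyle\lim_{t\to0^+}t^k\sum_ne^{-nt\varepsilon}\operatorname{tr}(\exp(tx)\,|\,E_n)=\sum a_jI(Y_j)$.

*Proof.* Choose a maximal torus $T\subset K$ whose Lie algebra contains $x$. We argue by induction on $k$, for all finitely generated, graded, $T$-equivariant $\mathbb C[\mathfrak p]$-modules with support of dimension at most $k$. On the right we take the $k$-dimensional part of the support cycle.

Both sides are additive in $E$, and are unchanged by a shift of degree or a twist by a character. By means of a prime filtration we may therefore assume $E=\mathbb C[Y]$, with $Y$ an irreducible $T$-stable cone. If $\dim Y<k$, both sides vanish by induction. The case $k=0$ is trivial.

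Otherwise choose a linear function $z$ of some weight $\lambda$ which is not identically zero on $Y$. Passing from $E$ to $E/zE$ multiplies the sum by $1-e^{t(\lambda(x)-\varepsilon)}$. By induction, the limit for $E$ is $I(\operatorname{div}z)/(\varepsilon-\lambda(x))$.

By (2.2), $d\Phi=\iota_V\omega$, where $V$ is $i$ times the vector field of $x$ plus $\varepsilon$ times the generator of scalar rotations. The form $\gamma=d^c\log|z|^2=d\arg z$ satisfies $\gamma(V)=\varepsilon-\lambda(x)$. Contracting the identity $\gamma\wedge\omega^k=0$ on $Y$ with $V$ gives $\gamma(V)\,\omega^k=-k\,d\Phi\wedge\gamma\wedge\omega^{k-1}$. The Poincaré-Lelong formula and an integration by parts now yield

$$I(\operatorname{div}z)=-\frac1{(2\pi)^k(k-1)!}\int_Ye^\Phi\,d\Phi\wedge\gamma\wedge\omega^{k-1}=(\varepsilon-\lambda(x))\,I(Y).\qquad\square$$

The next lemma allows us to remove the convergence factor.

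**3.4 Lemma.** *There is a constant $C$ such that $n\le C(|\lambda|+1)$ whenever the $K$-type of highest weight $\lambda$ occurs in $E_n$.*

*Proof.* After filtering $E$, we may assume it is a module over $A=\mathbb C[Y]$, with $Y$ an irreducible component of $\mathcal N\cap\mathfrak p$. Let $N\subset K$ be a maximal unipotent subgroup. The algebra $A^N$ and the $A^N$-module $E^N$ are finitely generated [Gr]. Choose nonzero homogeneous generators of $A^N$, of degrees $d_i>0$ and weights $\lambda_i$.

The orbits in $Y$ are stable under scaling, so $A$ has no nonzero $K$-invariants of positive degree. As $A$ is a domain, no nontrivial monomial in the generators has weight zero. Thus $0$ is not in the convex hull of the $\lambda_i$, and there is a linear form $\ell$ with $\ell(\lambda_i)\ge d_i$ for all $i$. It follows that $n\le\ell(\lambda)+\text{const}$. $\square$

*Proof of 3.2.* Kirillov's formula [BGV] reads $J_K^{1/2}(x)\chi_\tau(\exp x)=\hat\beta_\tau(x)$. Here $\beta_\tau$ is a positive measure of mass $\dim\tau$ on the $K_{\mathbb R}$-orbit of the highest weight plus half the sum of the positive roots. On $i\mathfrak k_{\mathbb R}\times\mathbb R$, with coordinates $(\xi,s)$, consider the positive measures

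$$m_t=t^k\sum_{n,\tau}[E_n:\tau]\;t_*(\beta_\tau\otimes\delta_n),\qquad m_0=\sum a_j\,(\mu,|v|^2)_*\big((\omega/2\pi)^k/k!\big|_{Y_j}\big),$$

where $t_*$ is push-forward under dilation by $t$.

By Lemma 3.3, the integral of $e^{B(\xi,x)-\varepsilon s}$ against $m_t$ tends to its integral against $m_0$. Lévy's continuity theorem shows that $e^{-s}m_t\to e^{-s}m_0$ weakly.

For $t\le1$, Lemma 3.4 gives $s\le C(|\xi|+1)$ on the support of $m_t$. The Hilbert function of $E$ gives $m_t\{s\le L\}\le C'L^k$ for $L\ge1$. So for a Schwartz function $\psi(\xi)$, the contribution of $\{s>L\}$ to $\int\psi\,dm_t$ tends to zero with $1/L$, uniformly in $t$. Therefore $\int\psi\,dm_t\to\int\psi\,dm_0$. For $\psi=\hat\varphi$ with $\varphi\in C_c^\infty(\mathfrak k_{\mathbb R})$, this is the assertion. $\square$

## 4. Nilpotent orbits

We now prove Theorem 1.5. The zero orbit is trivial, so we fix

$$Y=K\cdot e,\qquad\mathcal O=G_{\mathbb R}\cdot\tfrac12(e-f-h),\qquad k=\dim_{\mathbb C}Y\ge1,\tag{4.1}$$

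as in (1.3). We use the following result of Kronheimer [Kr] and Vergne [Ve1]. The properties listed are worked out in [Br, §§6–9], for orbits in $\mathfrak g_{\mathbb R}$.

**4.2 Theorem** (Kronheimer, Vergne). *There is a $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant diffeomorphism $\kappa:Y\to\mathcal O$, with $\kappa(e)=\frac12(e-f-h)$, such that*

a) *the $\mathfrak p$-component of $\kappa(v)$ is $\frac12(v-\bar v)$;*

b) *up to sign, $\kappa^*(\sigma/i)$ is a Kähler form $dd^c\rho$, where $\rho$ is smooth, positive and $K_{\mathbb R}$-invariant, and $\rho(zv)=|z|\rho(v)$ for $z\in\mathbb C^*$.*

In terms of the three hyperkähler moment maps $\zeta_1,\zeta_2,\zeta_3$ of the complex orbit, one restricts to the locus $\zeta_1\in\mathfrak k_{\mathbb R}$, $\zeta_2,\zeta_3\in i\mathfrak p_{\mathbb R}$. There $v=\zeta_2+i\zeta_3$, $\kappa(v)=\zeta_2\pm i\zeta_1$, and $\rho$ is the hyperkähler potential.

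By (2.2) and homogeneity, $\operatorname{pr}\circ\kappa=\pm\mu_\rho$. The sign is $+$, since $\operatorname{pr}\kappa(e)=-h/2$ and $B(\mu_\rho(e),h)=-\rho(e)<0$. Also $B(v,v)=B(\kappa(v),\kappa(v))=0$. Thus

$$\operatorname{pr}_*\beta_{\mathcal O}=\nu(Y,\rho),\qquad|\mu_\rho(v)|=|v|/\sqrt2 .\tag{4.3}$$

What remains is to replace $\rho$ by $|v|^2$. This needs some care, because $\rho$ is given only on $Y$, not on its closure.

Call $u:Y\to\mathbb R$ a *potential* if it is smooth, plurisubharmonic and $K_{\mathbb R}$-invariant, and $u(zv)=u(v)+\log|z|^2$. Then $\omega_u$ and $\mu_u$ descend to $\mathbb PY=Y/\mathbb C^*$. Let $m_u$ be the image under $\mu_u$ of the positive measure $(\omega_u/2\pi)^{k-1}/(k-1)!$ on $\mathbb PY$.

For $a>0$ put $r=ae^{au}$. The function $e^{au}$ has Kähler form $d(r\,d^cu)$ and moment map $r\mu_u$, and $d^cu$ restricts to the angular form on each $\mathbb C^*$-orbit. Hence

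$$\int\psi\;d\nu(Y,e^{au})=\int_0^\infty\!\!\int\psi(r\xi)\,dm_u(\xi)\;r^{k-1}dr,\tag{4.4}$$

whatever the value of $a$.

Both $\log|v|^2$ and $2\log\rho$ are potentials. For the second, note that $dd^c\log\rho$ descends to $\mathbb PY$ and agrees with $\rho^{-1}dd^c\rho$ on the kernel of $\partial\rho$. In view of (4.3) and (4.4), Theorem 1.5 follows from the next two lemmas.

**4.5 Lemma.** *The function $\rho(v)/|v|$ is bounded above and bounded away from zero.*

*Proof.* Let $u=2\log\rho$. Since $\mu_\rho=\frac12\rho\mu_u$, it suffices by (4.3) to bound $|\mu_u|$ on both sides. For $\zeta\in i\mathfrak k_{\mathbb R}$, the function $t\mapsto u(\exp(t\zeta)v)$ is convex, because $u$ is plurisubharmonic and $K_{\mathbb R}$-invariant.

Let $P\subset K$ be the parabolic subgroup of those $g$ for which $\exp(th)g\exp(-th)$ converges as $t\to-\infty$. As $K=K_{\mathbb R}P$, we may assume $v\in P\cdot e$. Then $e^{-2t}\exp(th)v$ converges in $Y$ as $t\to-\infty$. So the convex function $u(\exp(th)v)-4t$ has a finite limit at $-\infty$, and is nondecreasing. By (2.1), $-B(\mu_u(v),h)\ge2$. This is the lower bound.

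For the upper bound put $a=|\mu_u(v)|$, $\zeta=-\mu_u(v)/a$, and $F(t)=\rho(\exp(t\zeta)v)$. Then $\log F$ is convex, with slope $a$ at $0$. For $t\ge0$, using (2.1) and (4.3),

$$aF(0)e^{at}\le F'(t)\le\sqrt2\,|\exp(t\zeta)v|\le\sqrt2\,e^{Ct}|v|,$$

where $C$ bounds the operator norm of $\operatorname{ad}\zeta$ for all unit vectors $\zeta$. Hence $a\le C$. $\square$

**4.6 Lemma.** *The measure $m_u$ is the same for all potentials $u$ such that $u-\log|v|^2$ is bounded.*

The proof is the familiar comparison argument of pluripotential theory. See [BW] for related statements about torus actions.

*Proof.* Suppose first that two potentials differ by a function $g$ with compact support in $\mathbb PY$. Join them by $u_s=u+sg$, and put $n=k-1$. From (2.1), (2.2) and the contraction of $d^cg\wedge\omega_{u_s}^n=0$ with the vector fields of $\mathfrak k_{\mathbb R}$, we get

$$\tfrac{\partial}{\partial s}\big(\psi(\mu_{u_s})\,\omega_{u_s}^n\big)=d\big(n\,\psi(\mu_{u_s})\,d^cg\wedge\omega_{u_s}^{n-1}\big)$$

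for smooth $\psi$. By Stokes' theorem, the two potentials have the same measure.

Now let $u,u'$ be as in the statement. Choose $l$ such that the cone $\bar Y-Y$ is cut out by the forms of degree $l$ which vanish on it. Let $g_i$ be an orthonormal basis of these forms for a $K_{\mathbb R}$-invariant inner product. Then $w=\frac1l\log\sum|g_i|^2$ is a potential, and $w-u$ tends to $-\infty$ at the boundary of $\mathbb PY$.

Let $\widetilde\max$ be a regularized maximum [De, I.5.18]. It is smooth, convex and nondecreasing, commutes with adding a constant to both arguments, and equals $\max$ when the arguments differ by at least $1$. For $0<\delta<1$ and $C>0$, put

$$u_\delta=(1-\delta)u'+\delta w,\qquad\tilde u=\widetilde\max(u,\,u_\delta+C).$$

Then $\tilde u$ is a potential which equals $u$ outside a compact subset of $\mathbb PY$. So $m_{\tilde u}=m_u$. On a given relatively compact open set $\Omega\subset\mathbb PY$, we have $\tilde u=u_\delta+C$ once $C$ is large. For continuous $\psi\ge0$ it follows that

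$$\int\psi\,dm_u\ \ge\ \int_\Omega\psi(\mu_{u_\delta})\,(\omega_{u_\delta}/2\pi)^n/n!\,.$$

Let $\delta\to0$, and then let $\Omega$ exhaust $\mathbb PY$. This gives $m_u\ge m_{u'}$. By symmetry, equality holds. $\square$

## 5. Proof of Theorem 1.6

The idea is to regard $\nu$ as a homomorphism on equivariant homology, and to compare nilpotent orbits with closed orbits, whose measures are easy to describe. For $\mathrm{SL}(2,\mathbb R)$, the cone $\mathcal N\cap\mathfrak p$ consists of two lines. Their sum is homologous to a hyperbola, and any other nonzero combination, multiplied by the generator of $H^2_K(\mathrm{pt})$, is a nonzero multiple of the origin. Proposition 5.4 generalizes this.

We write $H^K_*$ for equivariant Borel-Moore homology with complex coefficients, and $R=\mathbb C[\mathfrak k]^K=H_K^*(\mathrm{pt})$. If $A$ is a closed, $K$-stable, semi-algebraic subset of a smooth $K$-variety $P$, then $H_*^K(A)$ is $H_K^*(P,P-A)$, reindexed. In particular it is a module over $H^*_K(P)$, and classes can be pulled back along maps of the ambient varieties.

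The long exact sequence of a closed subset gives the usual parity principle:

(5.1) *If $A$ has a finite filtration by closed $K$-stable subsets, and the successive differences have homology in even degrees only, then $H^K_*(A)$ has a corresponding filtration whose graded pieces are the homologies of the differences.*

A single orbit $K/K'$ has homology in even degrees only, since its homology is $H^*_{K'}(\mathrm{pt})$.

Put $Z=Z_1$. We extend $\nu$ to $H^K_*(Z)$ by the construction of twisted Duistermaat-Heckman distributions; compare [DPV]. Consider the Cartan complex of $K_{\mathbb R}$-equivariant currents on $\mathfrak p$ which are supported in some $Z_r$, with differential $d-2\pi i\,\iota_x$. It computes equivariant cohomology with supports in the family $\{Z_r\}$. So a class $c\in H_*^K(Z)$ determines, up to an exact term, a closed element $\sum P_a(x)\eta_a$, with polynomials $P_a$ and currents $\eta_a$. For the fundamental class of a closed $K$-stable subvariety, one can take the current of integration. Define

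$$\langle\nu(c),\psi\rangle=\sum_a\big\langle\eta_a,\ (P_a(\partial)\psi)(\mu)\;e^{\omega/2\pi}\big\rangle\qquad(\psi\in C_c^\infty(i\mathfrak k_{\mathbb R})),\tag{5.2}$$

where $P(\partial)$ is the constant coefficient operator that multiplies $e^{B(\cdot,x)}$ by $P(x)$.

The pairing makes sense by (2.4). It vanishes on exact elements by Stokes' theorem, since $\omega/2\pi+B(\mu,x)$ is equivariantly closed by (2.2). On fundamental classes it gives back (2.3). Finally, $\nu$ is $R$-linear if we let $F\in R$ act on distributions by the transpose of $F(\partial)$. On Fourier transforms this action is multiplication by $F$.

The $K$-orbit of a semisimple element $y\in\mathfrak p$ is closed [KR]. We use superscripts for centralizers.

**5.3 Lemma.** *Let $y\in Z$ be semisimple and $F\in R$. If $F\cdot\nu(K\cdot y)=0$, then $F$ vanishes on $\mathfrak k^y$.*

*Proof.* By Kempf-Ness [KN], we may choose $y$ in its orbit so that $\mu^{-1}(0)\cap K\cdot y=K_{\mathbb R}\cdot y$, and $\mathfrak k^y$ is then the complexification of $\mathfrak k^y_{\mathbb R}$. Thus $K_{\mathbb R}\cdot y$ is Lagrangian in $K\cdot y$. By the equivariant form of Weinstein's theorem, a neighborhood of it is isomorphic, as a Hamiltonian space, to a neighborhood of the zero section in $T^*(K_{\mathbb R}/K_{\mathbb R}^y)$. Both moment maps are proper. So $\nu(K\cdot y)$ agrees near $0$ with the Duistermaat-Heckman measure $\nu_0$ of the cotangent bundle.

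The measure $\nu_0$ is the $K_{\mathbb R}$-average of a Lebesgue measure on the orthogonal complement of $i\mathfrak k_{\mathbb R}^y$. It is homogeneous, so $F\cdot\nu_0$ is a finite sum of homogeneous distributions of distinct degrees. As this sum vanishes near $0$, it vanishes everywhere. Hence $F\hat\nu_0=0$. But $\hat\nu_0$ is the $K_{\mathbb R}$-average of a Lebesgue measure on $\mathfrak k^y_{\mathbb R}$, a positive measure whose support contains $\mathfrak k^y_{\mathbb R}$. $\square$

**5.4 Proposition.** *Let $c$ be a nonzero class in $H^K_*(\mathcal N\cap\mathfrak p)$. There are a semisimple $y\in Z$ and $F,F'\in R$, with $F|_{\mathfrak k^y}\neq0$, such that $F'c=F\,[K\cdot y]$ in $H^K_*(Z)$.*

The proof takes place on the Grothendieck-Springer space. Let $X$ be the variety of Borel subalgebras, $\mathfrak h$ the universal Cartan algebra, and $W$ the Weyl group. The map

$$q:\tilde{\mathfrak g}=\{(\mathfrak b,v)\in X\times\mathfrak g\mid v\in\mathfrak b\}\longrightarrow\mathfrak g$$

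is a proper map of smooth varieties, of degree $|W|$ [CG]. Through the Chern classes of homogeneous line bundles, the ring $S=R\otimes\mathbb C[\mathfrak h]$ maps to $H_K^*(\tilde{\mathfrak g})$. It therefore acts on $M=H^K_*(q^{-1}Z)$. For classes $c$ supported in $Z$ or in $\mathcal N\cap\mathfrak p$, the projection formula gives

$$q_*(s\cdot q^*c)=q_*(s)\,c\qquad(s\in S),\qquad\text{with }\ q_*(s)\in R,\quad q_*(1)=|W|.\tag{5.5}$$

There are finitely many $K$-orbits $Q$ in $X$. For each of them choose $\mathfrak b\in Q$, with nilradical $\mathfrak n$, and a $\theta$-stable Cartan subalgebra $\mathfrak t\oplus\mathfrak a\subset\mathfrak b$, where $\mathfrak t\subset\mathfrak k$ and $\mathfrak a\subset\mathfrak p$. Then

$$\mathfrak b\cap\mathfrak k=\mathfrak t\oplus(\mathfrak n\cap\mathfrak k),\qquad\mathfrak b\cap\mathfrak p=\mathfrak a\oplus(\mathfrak n\cap\mathfrak p).$$

The stabilizer $K_{\mathfrak b}$ acts trivially on $\mathfrak b/\mathfrak n=\mathfrak h$, so $H_K^*(Q)=\mathbb C[\mathfrak t]$. The homomorphism $S\to\mathbb C[\mathfrak t]$ is restriction along $\mathfrak t\to\mathfrak k$ and $\mathfrak t\hookrightarrow\mathfrak h$. It is surjective, and its kernel is a prime ideal $I_Q$.

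**5.6 Lemma.** *The $S$-module $M$ has a filtration with quotients $S/I_Q$, one for each orbit $Q$. The natural map $H^K_*(q^{-1}(\mathcal N\cap\mathfrak p))\to M$ is an isomorphism. The primes $I_Q$ are pairwise distinct.*

*Proof.* The part of $q^{-1}Z$ over $Q$ is an affine bundle, with fiber $\mathfrak n\cap\mathfrak p$, over $Q\times(\mathfrak a\cap Z)$. The second factor is a compact ball with trivial $K$-action. The corresponding part of $q^{-1}(\mathcal N\cap\mathfrak p)$ is the restriction of this bundle to $Q\times\{0\}$. Both have homology $S/I_Q$, in even degrees, and the inclusion induces an isomorphism. The first two assertions now follow from (5.1).

Suppose $I_Q=I_{Q'}$, and use primes for the data attached to $Q'$. Then $\mathfrak t$ and $\mathfrak t'$ have the same image in $\mathfrak h$, and elements $\zeta\in\mathfrak t$, $\zeta'\in\mathfrak t'$ with the same image are not separated by $R$. Being semisimple, such elements are $K$-conjugate. Choose $\zeta$ generic, so that the only roots which vanish on it are those which vanish on $\mathfrak t$. These are the roots with $\theta\alpha=-\alpha$. The element $\zeta'$ is then generic in $\mathfrak t'$ in the same sense. After moving $\mathfrak b'$ by $K$, we may assume $\zeta'=\zeta$.

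Now $\mathfrak b$ and $\mathfrak b'$ both contain $\zeta$ and assign it the same image in $\mathfrak h$. So they lie in one orbit of the connected group $L$ with Lie algebra $\mathfrak l=\mathfrak g^\zeta$. Since $\theta$ negates the roots of $\mathfrak l$, the Borel subalgebras $\mathfrak b\cap\mathfrak l$ and $\theta(\mathfrak b\cap\mathfrak l)$ of $\mathfrak l$ are opposite. Hence $\mathfrak l=(\mathfrak k\cap\mathfrak l)+(\mathfrak b\cap\mathfrak l)$, which means that $Q$ contains an open subset of the irreducible variety $L\cdot\mathfrak b$. The same holds for $Q'$. Therefore $Q=Q'$. $\square$

*Proof of 5.4.* By (5.5) and Lemma 5.6, $q^*c$ is nonzero in $M$. The submodule $S\cdot q^*c$ thus contains an element $m$ whose annihilator is prime. By Lemma 5.6, this prime is $I=I_Q$ for some $Q$.

Let $M[I]$ be the submodule of $M$ killed by $I$. For $Q'\ne Q$, the localization $(S/I_{Q'})_I$ contains no nonzero element killed by $I$. Indeed, it is zero unless $I_{Q'}\subsetneq I$, and in that case it is a domain in which $I$ has nonzero image. Consequently

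$$M[I]_I\ \text{ is one-dimensional over the residue field of }I,\text{ and is spanned by }m.\tag{5.7}$$

We now exhibit a second element of $M[I]$. Choose $y\in\mathfrak a\cap Z$ generic, so that the only roots which vanish on it are those with $\theta\alpha=\alpha$. Then $\mathfrak b\cap\mathfrak g^y$ is a $\theta$-stable Borel subalgebra of $\mathfrak g^y$. So $\mathfrak b\cap\mathfrak k^y$ is a Borel subalgebra of $\mathfrak k^y$, with Cartan subalgebra $\mathfrak t$. It follows that $K^y\cdot\mathfrak b$ is a finite union of flag varieties of $\mathfrak k^y$. In particular it is compact, with Euler characteristic $\chi>0$.

The orbit $\Sigma=K\cdot(\mathfrak b,y)$ fibers over the closed orbit $K\cdot y$ with this compact fiber. So $\Sigma$ is closed in $q^{-1}Z$ and defines a class $[\Sigma]\in M$. As in the case of $Q$, we have $H^*_K(\Sigma)=\mathbb C[\mathfrak t]=S/I$. Hence $[\Sigma]\in M[I]$, and (5.7) gives

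$$s_1[\Sigma]=s_2\cdot q^*c\qquad\text{for some }s_1,s_2\in S,\ s_1\notin I.\tag{5.8}$$

The domain $\mathbb C[\mathfrak t]$ is integral over the image of $R$. So some $F_0\in R$ restricts on $\mathfrak t$ to a nonzero multiple of the image of $s_1$. Let $\operatorname{eu}\in H^*_K(\Sigma)$ be the Euler class of the tangent bundle along the fibers of $\Sigma\to K\cdot y$. Since $S\to\mathbb C[\mathfrak t]$ is onto, there is an $s_3\in S$ such that $s_3s_1$ maps to $F_0\cdot\operatorname{eu}$. Multiply (5.8) by $s_3$ and apply $q_*$. By (5.5),

$$\chi\,F_0\,[K\cdot y]=q_*(s_3s_2)\,c .$$

Since $\mathfrak t\subset\mathfrak k^y$, we can take $F=\chi F_0$ and $F'=q_*(s_3s_2)$. $\square$

*Proof of Theorem 1.6.* Filter $\mathcal N\cap\mathfrak p$ by the dimension of the orbits. By (5.1), the classes $[\bar Y_j]$ are linearly independent in $H^K_*(\mathcal N\cap\mathfrak p)$. So if the constants $c_j$ are not all zero, Proposition 5.4 applies to $c=\sum c_j[\bar Y_j]$. Applying $\nu$, we find

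$$F'\cdot\sum c_j\,\nu(Y_j)=F\cdot\nu(K\cdot y).$$

The right-hand side is nonzero by Lemma 5.3. Hence $\sum c_j\nu(Y_j)\ne0$. $\square$

## 6. Completion of the proof of Theorem 1.4

Suppose first that $G_{\mathbb R}$ is connected and semisimple. Propositions 3.1 and 3.2, together with Theorem 1.5, give

$$t^d\theta_K(tx)\longrightarrow\sum b_j\,\widehat{\nu(Y_j)}(x),\qquad t^k\theta_K(tx)\longrightarrow\sum a_j\,\widehat{\nu(Y_j)}(x).\tag{6.1}$$

By Theorem 1.6, neither limit is zero. Hence $d=k$, and the two limits coincide. A second application of Theorem 1.6 gives $a_j=b_j$.

In general, let $G'_{\mathbb R}$ be the connected subgroup with Lie algebra $[\mathfrak g_{\mathbb R},\mathfrak g_{\mathbb R}]$. The restriction of $\pi$ to $G'_{\mathbb R}$ has finitely many composition factors $\pi_i$. Let $k_i$ be the dimension of $\operatorname{Ass}(\pi_i)$. The center of $\mathfrak g$ acts on $\pi$ by scalars, so $k=\max k_i$, and $\operatorname{Ass}(\pi)$ is the sum of the $\operatorname{Ass}(\pi_i)$ with $k_i=k$. Here each orbit is regarded as the sum of its connected components.

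Likewise $\theta_\pi$ is $\sum\theta_{\pi_i}$ times an exponential function on the center, and this factor does not affect (1.2). By the case already proved, $t^k\theta_{\pi_i}(tx)$ tends to zero if $k_i<k$. If $k_i=k$, it tends to a nonzero combination of the $\hat\beta_j$ with nonnegative coefficients. No cancellation is possible. Thus $d=k$, and $\operatorname{WF}(\pi)$ is the sum of the $\operatorname{WF}(\pi_i)$ with $k_i=k$.

Finally, (1.3) is defined by the same triples for $G_{\mathbb R}$ and $G'_{\mathbb R}$, so it matches the connected components of corresponding orbits. Theorem 1.4 follows. $\square$
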